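\documentclass[10pt,letterpaper]{amsart}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,parskip,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
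\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bet}{\beta_1^{(2)}}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\title{Free Entropy Detects Free Splittings of Finitely Presented Group Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finitely presented icc group whose generators have non-microstates free entropy dimension greater than one, or equivalently, whose first $L^2$-Betti number is positive. We prove that $L(G) \cong L(G) * L(\F_\infty)$, and we give a version of this isomorphism conditional on a subgroup. For sofic $G$, it follows that $L(G)$ is a free product of diffuse algebras if and only if $\bet(G) > 0$. We also deduce that every finitely presented group with positive first $L^2$-Betti number is Cartan-rigid.
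\end{abstract}

\maketitle

\section{Introduction}

Voiculescu introduced free entropy to measure how much freeness a tuple $\bX$ of self-adjoint operators contains. It comes in a microstates version $\chi$ \cite{Voi94} and a non-microstates version $\chi^*$ \cite{Voi98}. Biane, Capitaine, and Guionnet proved that $\chi \leq \chi^*$ \cite{BCG}, and Jekel and Pi gave an elementary proof which also applies to entropy conditioned on a subalgebra \cite{JP}. The behavior of the two entropies under small semicircular perturbations defines the free entropy dimensions $\delta_0(\bX) \leq \delta^*(\bX)$. Most applications of these quantities have a common form: if the entropy of a generating tuple is large, then the von Neumann algebra shares some property of free products, such as primeness or the absence of Cartan subalgebras \cite{Voi96,Jung,Hayes}.

Two of the original hopes for the theory failed in 2026. The entropies $\chi$ and $\chi^*$ can differ when both are finite \cite{OAIentropy,Jekel}, and the free group factors are all isomorphic \cite{OAIiso}. A qualitative question remains. When the entropy is large, is this because the algebra \emph{is} a free product? The question is most concrete for the generators $\bX$ of an infinite finitely generated group $G$, where $\delta^*(\bX) = 1 + \bet(G)$ by a theorem of Mineyev and Shlyakhtenko \cite{MS}. Positivity of $\bet(G)$ implies primeness of $L(G)$ \cite{Peterson}, and under further hypotheses it implies absence or uniqueness of Cartan subalgebras \cite{PV,DI}. Shlyakhtenko recently showed that $\delta_0(\bX) = \delta^*(\bX)$ when $G$ is finitely presented and $L(G)$ is Connes-embeddable \cite{Shl26}. For groups that do not themselves split, free product decompositions of $L(G)$ have been found in particular families, notably Fuchsian groups \cite{ShlFuchsian}.

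In this paper, we answer the question for all finitely presented icc groups: if $\delta^*(\bX) > 1$, then $L(G)$ has $L(\F_\infty)$ as a free factor. No approximation property of $G$ and no decay condition on its cocycles is assumed. The result is a von Neumann algebraic counterpart of Stallings' theorem on ends of groups \cite{Stallings}, with $\ell^2(G)$ in place of the group ring as the module of coefficients. It applies, for instance, to every torsion-free group with a finite presentation having at least two more generators than relations.

The proof builds on two earlier works. From OpenAI's isomorphism of the free group factors \cite{OAIiso} we take the overall plan, which is to integrate a derivation that is small on the generators but large on a long word, and then to run an approximate intertwining. From Shlyakhtenko \cite{Shl26}, who continues the stochastic approach of \cite{Shl09,DabSPDE}, we take the existence of cocycles that integrate to embeddings $L(G) \to L(G) * L(\F_\infty)$. Two obstacles separate these ingredients from the theorem. First, the embeddings are not known to come from a flow of automorphisms. We extend them to automorphisms by reversing time, and afterwards use only their first derivative. Second, when $\bet(G) < 1$, the non-inner cocycles have too small a dimension to move any group element in all directions. We therefore leave the group: we cut a circular element into small corners, and rotate each corner into a random linear combination of long words.

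The main results are the following.
\begin{itemize}
\item If $G$ is finitely presented and icc and $\bet(G) > 0$, then $L(G) \cong L(G) * L(\F_\infty)$. The isomorphism can be chosen to fix $L(H)$ pointwise, for any finitely generated subgroup $H$ on which some non-inner $\ell^2$-cocycle of $G$ vanishes (Theorem \ref{thm: main}).
\item If $G$ is finitely presented, icc, and sofic, then $\bet(G) > 0$ if and only if $L(G)$ is a free product of diffuse algebras. This holds if and only if $L(G)$ is generated over some diffuse subalgebra by a tuple of finite conditional free entropy (Corollary \ref{cor: dichotomy}).
\item If $G$ is finitely presented and $\bet(G) > 0$, then the crossed product of every free ergodic probability measure preserving action of $G$ has a unique Cartan subalgebra up to unitary conjugacy (Corollary \ref{cor: Cartan}). Popa and Vaes proved this for weakly amenable groups with $\bet(G) > 0$ \cite{PV}, and the case of arbitrary groups is a well-known problem \cite{IoanaICM}.
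\end{itemize}
The sections are arranged as follows.
\begin{itemize}
\item \S \ref{sec: prelim} collects background on approximate intertwining and circular elements.
\item \S \ref{sec: cocycles} selects a cocycle and finds group elements on which it is large and evenly spread.
\item \S \ref{sec: tangent} constructs automorphisms of $L(G) * L(\F_\infty)$ and describes their derivatives.
\item \S \ref{sec: rotation} uses these automorphisms to rotate a circular element into $L(G)$.
\item \S \ref{sec: main} proves the main theorem and its corollaries.
\end{itemize}

\section{Background on operator algebras and free probability} \label{sec: prelim}

\subsection{Tracial von Neumann algebras}

All tracial von Neumann algebras have separable predual, and all traces are denoted by $\tau$. We write $\norm{x}_p = \tau(|x|^p)^{1/p}$, $\norm{x}$ for the operator norm, and $\ip{x,y} = \tau(x^*y)$. For an inclusion $\cM \subseteq \cN$, the trace-preserving conditional expectation is $E_\cM$, and $\dist(y,\cM) = \norm{y - E_\cM(y)}_2$. The group of trace-preserving automorphisms of $\cN$ that fix a subalgebra $\cB$ pointwise is $\Aut_\cB(\cN)$. These automorphisms act unitarily on $L^2(\cN)$.

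The isomorphism will come from the following version of the one-sided intertwining argument (compare \cite[\S 2.3]{Rordam}).

\begin{lemma} \label{lem: intertwining}
Let $\cB \subseteq \cM \subseteq \cN$. Suppose that for all finite sets $\cE \subseteq \cM$ and $\cY \subseteq \cN$ and all $\gamma > 0$, there is $\alpha \in \Aut_\cB(\cN)$ such that
\[
\norm{\alpha(x) - x}_2 < \gamma \quad (x \in \cE), \qquad \dist(\alpha(y),\cM) < \gamma \quad (y \in \cY).
\]
Then for every finite $\cE_0 \subseteq \cM$ and $\epsilon > 0$, there is a trace-preserving isomorphism $\sigma: \cM \to \cN$ which fixes $\cB$ pointwise and satisfies $\norm{\sigma(x) - x}_2 < \epsilon$ for $x \in \cE_0$.
\end{lemma}

\begin{proof}
Let $(x_n)$ and $(y_n)$ be $\norm{\cdot}_2$-dense sequences in $\cM$ and $\cN$, and let $\sigma_0 = \operatorname{id}$. Given $\sigma_{n-1}$ and $\cE_{n-1}$, apply the hypothesis to $\cE_{n-1}$, $\{\sigma_{n-1}^{-1}(y_j) : j \leq n\}$, and $2^{-n}\epsilon$ to obtain $\alpha_n$. Set
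\[
\sigma_n = \sigma_{n-1}\alpha_n^{-1}, \qquad z_{n,j} = E_\cM(\sigma_n^{-1}(y_j)), \qquad \cE_n = \cE_{n-1} \cup \{x_n, z_{n,1},\dots,z_{n,n}\}.
\]
Then $\norm{\sigma_n(x) - \sigma_{n-1}(x)}_2 < 2^{-n}\epsilon$ for $x \in \cE_{n-1}$. Hence $\sigma_n|_\cM$ converges pointwise in $\norm{\cdot}_2$ to a trace-preserving $*$-homomorphism $\sigma$, which fixes $\cB$ and moves $\cE_0$ by less than $\epsilon$. Since $\norm{\sigma_n(z_{n,j}) - y_j}_2 < 2^{-n}\epsilon$, we have $\norm{\sigma(z_{n,j}) - y_j}_2 < 2^{1-n}\epsilon$. Thus the von Neumann algebra $\sigma(\cM)$ is dense in $\cN$, and so equals $\cN$.
\end{proof}

\subsection{Circular elements}

\begin{notation}
Let $\cM^e = \cM \vt \cM^{\mathrm{op}}$, with product $(x \otimes y)(x' \otimes y') = xx' \otimes y'y$. For $Z$ in an algebra containing $\cM$, write $(x \otimes y) \# Z = xZy$. The formula $(x \otimes y)^\dagger = y^* \otimes x^*$ defines a conjugate-linear $*$-automorphism of $\cM^e$ which preserves every $p$-norm.
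\end{notation}

A \emph{circular element} is $C = (S_1 + iS_2)/\sqrt{2}$, where $S_1$ and $S_2$ are free standard semicircular elements. Thus $\norm{C}_2 = 1$ and $\norm{C} = 2$. The next statements are standard consequences of the free Wick formula.

\begin{fact} \label{fact: circular}
Let $C_1, C_2, \dots$ be free circular elements, free from $\cM$, and let $\cN = \cM * \mathrm{W}^*(C_1,C_2,\dots)$.
\begin{enumerate}[(1)]
\item The maps $T \mapsto T \# C_1$ and $T \mapsto T \# C_1^*$ extend to isometries $L^2(\cM^e) \to L^2(\cN)$ with orthogonal ranges, and $(T \# C_1)^* = T^\dagger \# C_1^*$.
\item For unitaries $u, v \in \cM$, some element of $\Aut_\cM(\cN)$ sends $C_1$ to $uC_1v$ and fixes the other $C_j$. Every unitary linear substitution of $C_1,\dots,C_k$ also defines an element of $\Aut_\cM(\cN)$.
\item The spaces $L^2(\cM * \mathrm{W}^*(C_j)) \ominus L^2(\cM)$ are mutually orthogonal.
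\end{enumerate}
\end{fact}

\section{Cocycles into the regular representation} \label{sec: cocycles}

\subsection{Tame cocycles}

Let $G$ be a group with a finite symmetric generating set $\Sigma$. We write $u_g$ for the canonical unitaries of $L(G)$, and we identify $\ell^2(G)$ with $L^2(L(G))$. A \emph{cocycle} is a map $c: G \to \ell^2(G)$ with $c(gh) = c(g) + u_g c(h)$. It is \emph{inner} if $c(g) = (1 - u_g)\xi$ for some $\xi \in \ell^2(G)$, and \emph{real} if all the coefficients $c(g)(h)$ are real. If $G$ is non-amenable, the inner cocycles form a closed subspace of $\ell^2(G)^\Sigma$. Moreover, $\bet(G) > 0$ if and only if $G$ is non-amenable and has a non-inner cocycle.

It is convenient to name the condition introduced in \cite[(1.4)]{Shl26}.

\begin{definition}
A real cocycle $c$ is \emph{tame} if there is $L < \infty$ such that, in the full group $\mathrm{C}^*$-algebra of $G$,
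\[
\sum_{s \in \Sigma} \sum_{h \in G} c(s)(h)^2 \, (1-h)^*(1-h) \leq L \sum_{s \in \Sigma} (1-s)^*(1-s).
\]
\end{definition}

\begin{fact}[{Shlyakhtenko \cite[Proposition 2.3]{Shl26}}] \label{fact: tame}
Let $I$ be finite, let $\cJ \in M_{I \times \Sigma}(\R G)$, and let $P$ be the projection of $\ell^2(G)^\Sigma$ onto $\ker \cJ$. There is a matrix $\Lambda \in M_\Sigma(L(G))$ with real Fourier coefficients such that $0 \leq \Lambda \leq P$, the support of $\Lambda$ is $P$, and in the full group $\mathrm{C}^*$-algebra,
\[
\sum_{s,s' \in \Sigma} \sum_{h \in G} \Lambda_{s,s'}(h)^2 \, (1-h)^*(1-h) \leq \sum_{s \in \Sigma} (1-s)^*(1-s).
\]
\end{fact}

\begin{corollary} \label{cor: cocycle}
Let $G$ be finitely presented and non-amenable, and let $H \leq G$ be a finitely generated subgroup on which some non-inner cocycle of $G$ vanishes. Then there is a tame non-inner cocycle $c$ which vanishes on $H$ and takes its values in $L(G)$.
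\end{corollary}

\begin{proof}
For a word $w = s_1 \cdots s_\ell$ in $\Sigma$, let $\cJ_w \xi = \sum_i u_{s_1 \cdots s_{i-1}} \xi_{s_i}$ for $\xi \in \ell^2(G)^\Sigma$. Let $\cJ$ have one row $\cJ_w$ for each relator of a finite presentation on $\Sigma$ (including the words $ss^{-1}$), and one for a word representing each generator of $H$. Evaluation on $\Sigma$ identifies the cocycles vanishing on $H$ with $\ker \cJ$. So each column of the matrix $\Lambda$ in Fact \ref{fact: tame} is a tame cocycle that vanishes on $H$ and takes values in $L(G)$. The columns generate $\ker \cJ$ as a closed right $L(G)$-module. The inner cocycles form a closed right submodule which does not contain $\ker \cJ$, so some column is not inner.
\end{proof}

\begin{notation} \label{not: standing}
Until the end of \S \ref{sec: rotation}, $G$ is a finitely generated non-amenable icc group, and $c$ is a tame non-inner cocycle with values in $L(G)$ that vanishes on a subgroup $H$. We put $\cM = L(G)$ and $\cB = L(H)$. Define a linear map $\partial: \C G \to \cM^e$ by
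\[
\partial(u_g) = i \sum_{h \in G} c(g)(h)\, u_h \otimes u_{h^{-1}g}.
\]
The map $u_h \mapsto u_h \otimes u_{h^{-1}}$ extends to a trace-preserving embedding $\cM \to \cM^e$, and $\partial(u_g)$ is $i(1 \otimes u_g)$ times the image of $c(g)$. Thus $\partial(u_g)$ does lie in $\cM^e$, and $\norm{\partial(u_g)}_p = \norm{c(g)}_p$ for all $p$. The cocycle identity gives the Leibniz rule
\begin{equation} \label{eq: Leibniz}
\partial(xy) = (1 \otimes y)\partial(x) + (x \otimes 1)\partial(y).
\end{equation}
\end{notation}

\subsection{Random walks}

Groups with $\bet > 0$ are not inner amenable \cite{CSU,TD}. Since $G$ is icc, this says that the conjugation representation on $\ell^2(G \setminus \{e\})$ has no almost invariant vectors. We use it in the following form.

\begin{fact} \label{fact: gap}
Let $\nu$ be the average of the point mass at $e$ and the uniform measure on $\Sigma$, and let $\Phi(x) = \sum_g \nu(g) u_g x u_g^*$. There is $\rho < 1$ such that $\norm{\Phi^n(x) - \tau(x)}_2 \leq \rho^n \norm{x}_2$ for all $x \in \cM$ and $n \in \N$. Consequently, $\norm{(\Phi^n \otimes \Phi^n)(\Gamma) - \tau(\Gamma)}_2 \leq \rho^n \norm{\Gamma}_2$ for $\Gamma \in \cM^e$.
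\end{fact}

We also need elements $g$ for which $c(g)$ is large but is not concentrated on a projection of small trace. For this we use the familiar fact that a harmonic cocycle is a martingale along a random walk (see e.g.\ \cite{EO}).

\begin{lemma} \label{lem: long words}
There is a constant $K$ such that $\norm{c(g)}_2$ is unbounded on the set of $g \in G$ satisfying $\norm{c(g)}_8 \leq K \norm{c(g)}_2$.
\end{lemma}

\begin{proof}
By Kesten's criterion, $\sum_{s \in \Sigma} (1 - u_s)$ is invertible. Hence there is $\xi \in \cM$ such that the cocycle $c_0(g) = c(g) - (1 - u_g)\xi$ satisfies $\sum_{s \in \Sigma} c_0(s) = 0$. Because $\norm{c(g) - c_0(g)} \leq 2\norm{\xi}$, it suffices to prove the lemma for $c_0$. Since $c$ is not inner, $v = |\Sigma|^{-1} \sum_s \norm{c_0(s)}_2^2$ is positive.

Let $s_1, s_2, \dots$ be independent and uniform in $\Sigma$, and let $X_n = c_0(s_1 \cdots s_n)$. The differences $d_n = X_n - X_{n-1} = u_{s_1 \cdots s_{n-1}} c_0(s_n)$ are uniformly bounded in operator norm and have conditional mean zero. In particular, $\E \norm{X_n}_2^2 = nv$.

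Let $m_n = \E \norm{X_n}_8^8$, and expand $\tau((X_n^*X_n)^4)$ using $X_n = X_{n-1} + d_n$. The terms with exactly one factor $d_n$ or $d_n^*$ have mean zero. By H\"older's inequality, a term with $j \geq 2$ such factors is at most $\norm{d_n}^j \norm{X_{n-1}}_8^{8-j}$ in absolute value. Therefore $m_n \leq m_{n-1} + K_1(1 + m_{n-1}^{3/4})$ for a constant $K_1$. By induction, $m_n \leq K_2 n^4$ for a constant $K_2$. It follows that
\[
\frac{\norm{X_n}_2^2}{n} - \frac{v}{2K_2} \frac{\norm{X_n}_8^8}{n^4} \geq \frac{v}{2}
\]
holds in expectation, and hence for some outcome. For that outcome, $\norm{X_n}_2^2 \geq nv/2$ and
\[
\norm{X_n}_8^8 \leq \frac{2K_2}{v}\, n^3 \norm{X_n}_2^2 \leq \frac{16K_2}{v^4} \norm{X_n}_2^8. \qedhere
\]
\end{proof}

\section{Automorphisms and Tangent Derivations} \label{sec: tangent}

From now on, $\cF = \mathrm{W}^*(C_1,C_2,\dots) \cong L(\F_\infty)$ is generated by free circular elements, $\cN = \cM * \cF$, and $C = C_1$.

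\subsection{Time reversal}

We first recall Shlyakhtenko's construction, referring to \cite{BS} for free stochastic calculus. Fix $t > 0$. Let $(\widetilde S_h)_{h \in G}$ be freely independent free Brownian motions on $[0,t]$, and let $\cW$ be the von Neumann algebra they generate. For $g, h \in G$, put $Z_g = \sum_{k} c(g)(k) \widetilde S_k$, and define unitaries $V_g(r)$ and self-adjoint elements $S_h(r)$ by
\begin{equation} \label{eq: SDE}
dV_g = i\, dZ_g\, V_g - \tfrac12 \norm{c(g)}_2^2\, V_g\, dr, \quad V_g(0) = 1, \qquad S_h(r) = \int_0^r V_h^* \, d\widetilde S_h \, V_h.
\end{equation}

\begin{fact}[{Shlyakhtenko \cite[Lemmas 3.2 and 3.4]{Shl26}}] \label{fact: SDE}
With this notation, the following hold.
\begin{enumerate}[(1)]
\item The $S_h$ are freely independent free Brownian motions.
\item There is a trace-preserving action $\kappa$ of $G$ on $\cW$ with $\kappa_g(S_h(r)) = S_{gh}(r)$ and $V_{gh}(t) = V_g(t)\kappa_g(V_h(t))$.
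\item Because $c$ is tame, the $S_h$ generate $\cW$.
\end{enumerate}
Consequently, if $\cW_h = \mathrm{W}^*(S_h(r) : r \leq t)$, then $\cW \rtimes_\kappa G = \cM * \cW_e$ and $S_h = u_h S_e u_h^*$.
\end{fact}

In \cite{Shl26}, this gives the embedding $u_g \mapsto V_g(t)u_g$ of $\cM$ into $\cM * \cW_e$. We show that the embedding extends to an automorphism by applying Fact \ref{fact: SDE} a second time, to the reversed Brownian motions. Time reversal of free diffusions was studied in general by Dabrowski \cite{DabReversal}; the present case can be done by hand.

\begin{proposition} \label{prop: automorphisms}
There are $\theta_\epsilon \in \Aut_\cB(\cN)$ for $\epsilon > 0$ which fix $\cF$ pointwise and satisfy
\[
\norm{\theta_\epsilon(x) - x - \epsilon\, \partial(x) \# (C + C^*)}_2 = o(\epsilon) \quad \text{as } \epsilon \to 0, \qquad \text{for all } x \in \C G.
\]
\end{proposition}

\begin{proof}
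Let $\widetilde S_h'(r) = \widetilde S_h(t-r) - \widetilde S_h(t)$. These are again freely independent free Brownian motions generating $\cW$. Define $Z_g'$, $V_g'$, and $S_h'$ from them as in \eqref{eq: SDE}.

We first claim that
\begin{equation} \label{eq: reversed V}
V_g'(r) = V_g(t-r)V_g(t)^*.
\end{equation}
Write $a = \norm{c(g)}_2^2$. The increment $V_g(s+\ell)V_g(s)^*$ belongs to the algebra generated by the increments of the Brownian motions on $[s,s+\ell]$. By \eqref{eq: SDE} and the It\^o isometry, it has trace $e^{-a\ell/2}$ and equals $1 + i(Z_g(s+\ell) - Z_g(s)) + O(\ell)$ in $L^2$. Now divide $[0,r]$ into $n$ intervals of length $\ell$, and factor the two sides of \eqref{eq: reversed V} into their increments, as $v_n' \cdots v_1'$ and $v_n \cdots v_1$. The unitaries $v_j'$ and $v_j$ lie in the same increment algebra, and these algebras are free as $j$ varies. Both have trace $e^{-a\ell/2}$, and both equal $1 + i(Z_g'(j\ell) - Z_g'((j-1)\ell)) + O(\ell)$ in $L^2$. Thus
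\[
\tau(v_j^*v_j') = \tau(v_j^*) + \tau(v_j') - 1 + \ip{v_j - 1, v_j' - 1} = 1 + O(\ell^{3/2}).
\]
By freeness, $\ip{v_n \cdots v_1, v_n' \cdots v_1'} = \prod_j \tau(v_j^*v_j')$, which tends to $1$ as $n \to \infty$. This proves \eqref{eq: reversed V}.

Next, we claim that
\begin{equation} \label{eq: reversed S}
S_h'(r) = -V_h(t)\bigl(S_h(t) - S_h(t-r)\bigr)V_h(t)^*.
\end{equation}
Let $t - r = r_0 < \dots < r_n = t$ be equally spaced, and let $\Delta_j = \widetilde S_h(r_j) - \widetilde S_h(r_{j-1})$. By \eqref{eq: reversed V}, the Riemann sums for the two integrals give the $L^2$-limits
\[
S_h(t) - S_h(t-r) = \lim_n \sum_j V_h(r_{j-1})^* \Delta_j V_h(r_{j-1}), \qquad
-V_h(t)^* S_h'(r) V_h(t) = \lim_n \sum_j V_h(r_j)^* \Delta_j V_h(r_j).
\]
The two sums differ by $\sum_j V_h(r_{j-1})^* y_j V_h(r_{j-1})$, where $y_j = w_j^*\Delta_j w_j - \Delta_j$ and $w_j = V_h(r_j)V_h(r_{j-1})^*$. Each $y_j$ has trace zero and is free from the Brownian motions up to time $r_{j-1}$, so the terms of this sum are orthogonal. Also $\norm{y_j}_2 \leq 2\norm{\Delta_j} \norm{w_j - 1}_2 = O(1/n)$. The difference is therefore $O(n^{-1/2})$ in $L^2$, which proves \eqref{eq: reversed S}.

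Abbreviate $V_h = V_h(t)$. By Fact \ref{fact: SDE}, $\cW$ is the free product of the algebras $\cW_h$. By the same fact for the reversed motions and \eqref{eq: reversed S}, it is also the free product of the algebras $V_h \cW_h V_h^*$. Hence there is a trace-preserving automorphism $\Theta$ of $\cW$ that agrees with $\Ad V_h$ on each $\cW_h$. The identity $V_{gh} = V_g \kappa_g(V_h)$ shows that $\Theta \kappa_g = \Ad(V_g) \kappa_g \Theta$ on each $\cW_h$, and thus on $\cW$. So $\Theta$ extends to a trace-preserving automorphism of $\cW \rtimes G = \cM * \cW_e$ with $\Theta(u_g) = V_g u_g$. Since $V_g = 1$ for $g \in H$, and in particular for $g = e$, it fixes $\cB$ and $\cW_e$.

It remains to expand $\Theta(u_g)$ as $t \to 0$. We have $V_g = 1 + iZ_g(t) + O(t)$ in $L^2$. By the It\^o isometry and dominated convergence,
\[
\norm[\Big]{Z_g(t) - \sum_h c(g)(h) S_h(t)}_2^2 = \sum_h c(g)(h)^2 \int_0^t 2\bigl(1 - e^{-r\norm{c(h)}_2^2}\bigr)\,dr = o(t).
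\]
Therefore $\Theta(u_g) = u_g + \partial(u_g) \# S_e(t) + o(t^{1/2})$. The algebra $\cW_e$ is generated by a countably infinite free semicircular family containing $t^{-1/2}S_e(t)$. Take $t = 2\epsilon^2$, and identify $\cW_e$ with $\cF$ so that $S_e(t)$ corresponds to $\epsilon(C + C^*)$. Then $\Theta$ becomes the required automorphism $\theta_\epsilon$.
\end{proof}

\subsection{Tangent derivations and their properties}

The automorphisms $\theta_\epsilon$ need not form a group. We will use only their derivative at zero. Let $\cN_0 \subseteq \cN$ be the $*$-algebra generated by $\C G$ and the $C_j$.

\begin{definition}
A linear map $D: \cN_0 \to L^2(\cN)$ is a \emph{tangent derivation} if there are $\theta_\epsilon \in \Aut_\cB(\cN)$ for $\epsilon > 0$ such that $\norm{\theta_\epsilon(x) - x - \epsilon Dx}_2 = o(\epsilon)$ for every $x \in \cN_0$.
\end{definition}

Since $\theta_\epsilon(xy) - xy = (\theta_\epsilon(x) - x)\theta_\epsilon(y) + x(\theta_\epsilon(y) - y)$, it is enough for the derivative to exist on generators of $\cN_0$, and $D$ satisfies the Leibniz rule. In particular, Proposition \ref{prop: automorphisms} gives a tangent derivation $D_0$ with $D_0 C_j = 0$ for all $j$ and $D_0 x = \partial(x) \# (C + C^*)$ for $x \in \C G$.

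\begin{lemma} \label{lem: calculus}
Tangent derivations have the following properties.
\begin{enumerate}[(1)]
\item They form a real vector space, and each satisfies $\ip{Dx,y} = -\ip{x,Dy}$ for $x, y \in \cN_0$.
\item If $D$ is tangent and $\beta \in \Aut_\cM(\cN)$ satisfies $\beta(\cN_0) = \cN_0$, then $\beta D \beta^{-1}$ is tangent.
\item If $D$ is tangent and $t > 0$, there are $\alpha_n \in \Aut_\cB(\cN)$ such that for all $x \in \cN_0$ and $\omega \in \R$,
\[
\limsup_{n \to \infty} \norm{\alpha_n(x) - e^{i\omega t}x}_2 \leq t \norm{Dx - i\omega x}_2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta_\epsilon$ and $\theta_\epsilon'$ have derivatives $D$ and $D'$. These unitaries and their inverses converge strongly to the identity on $L^2(\cN)$, because $\cN_0$ is dense. Hence $\theta_\epsilon \theta_\epsilon'$, $\theta_\epsilon^{-1}$, and $\theta_{r\epsilon}$ for $r > 0$ have derivatives $D + D'$, $-D$, and $rD$. Differentiating $\ip{\theta_\epsilon x, \theta_\epsilon y} = \ip{x,y}$ finishes the proof of (1). For (2), use $\beta\theta_\epsilon\beta^{-1}$. For (3), let $\alpha_n = (\theta_{t/n})^n$. By telescoping,
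\[
\norm{\alpha_n(x) - e^{i\omega t}x}_2 \leq n \norm{\theta_{t/n}(x) - e^{i\omega t/n}x}_2 \longrightarrow t \norm{Dx - i\omega x}_2. \qedhere
\]
\end{proof}

These operations let us insert an arbitrary algebraic tensor between $\partial(x)$ and $C$. Doing so moves $C$ in a complicated way, but averaging over many circular elements leaves only the component of that motion in $L^2(\cM)$. We write $\C G \odot \C G$ for the algebraic tensor product inside $\cM^e$.

\begin{lemma} \label{lem: directions}
Let $T \in \C G \odot \C G$. There is a unique $\eta_T \in L^2(\cM)$ such that
\begin{equation} \label{eq: score}
\ip{\eta_T, x} = \tau(\partial(x)T) \quad \text{for all } x \in \C G.
\end{equation}
For every $\gamma > 0$, there is a tangent derivation $D$ with $\norm{DC + \eta_T}_2 < \gamma$ and
\begin{equation} \label{eq: direction}
Dx = (\partial(x)T) \# C + (\partial(x)T^\dagger) \# C^* \quad \text{for all } x \in \C G.
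\end{equation}
\end{lemma}

\begin{proof}
First let $T = \zeta u_g \otimes u_h$ with $|\zeta| = 1$. Let $\beta \in \Aut_\cM(\cN)$ send $C_1$ to $\zeta u_g C_1 u_h$ and fix the other $C_j$. Then $D_1 = \beta D_0 \beta^{-1}$ is tangent and satisfies \eqref{eq: direction}. Moreover, $D_1 C_j = 0$ for $j \neq 1$, and $D_1C_1 \in L^2(\cM * \mathrm{W}^*(C_1))$ by the Leibniz rule. Taking real linear combinations, we obtain a tangent derivation $D_1$ with these properties for every $T \in \C G \odot \C G$. For $x \in \C G$,
\[
\ip{D_1C_1, x} = -\ip{C_1, D_1x} = -\tau(\partial(x)T).
\]
So $\eta_T = -E_\cM(D_1C_1)$ is the unique solution of \eqref{eq: score}.

Let $D_j$ be the conjugate of $D_1$ by the automorphism exchanging $C_1$ and $C_j$. Put $D' = k^{-1/2}\sum_{j=1}^k D_j$ and $C' = k^{-1/2}\sum_{j=1}^k C_j$. Then $D'$ satisfies \eqref{eq: direction} with $C'$ in place of $C$, and
\[
D'C' + \eta_T = \frac{1}{k} \sum_{j=1}^k (D_jC_j + \eta_T).
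\]
The summands have equal norms and are orthogonal by Fact \ref{fact: circular}(3). Thus $\norm{D'C' + \eta_T}_2 < \gamma$ for large $k$. Finally, conjugate $D'$ by a unitary substitution that takes $C'$ to $C$.
\end{proof}

\begin{remark}
Equation \eqref{eq: score} is the integration-by-parts relation defining a free score function, here for the derivation $x \mapsto \partial(x)T$. The next section looks for $w$ with $\partial(w)T$ close to a projection and $\eta_T$ close to $w$. In other words, it looks for near equality in the free Cram\'er--Rao inequality on a corner.
\end{remark}

\section{Rotating a Circular Element into the Group Factor} \label{sec: rotation}

\subsection{Random compressions}

The operator $\partial(u_g)\partial(u_g)^*$ may have a large kernel. We will see that a small random compression of it is nevertheless close to a scalar, just as a wide Gaussian matrix is close to a multiple of a coisometry.

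\begin{notation} \label{not: R}
Let $a, b \in \C G$ be self-adjoint contractions, let $A = a \otimes b$, and let $n, k \in \N$. For $j = 1,\dots,k$, let $g_j$ and $h_j$ have distribution $\nu^{*n}$ and let $\zeta_j$ be uniform in $\{\pm 1, \pm i\}$, all independent. Set
\[
A_j = A(u_{g_j} \otimes u_{h_j}), \qquad R = k^{-1/2} \sum_{j=1}^k \zeta_j A_j.
\]
The random element $R \in \C G \odot \C G$ takes only finitely many values.
\end{notation}

\begin{lemma} \label{lem: compression}
Let $\lambda = 2\tau(A^2) + 3\rho^{n/2} + k^{-1/2}$, with $\rho$ as in Fact \ref{fact: gap}. For every $\Gamma \in \cM^e$ and every unitary $v \in \cM$,
\begin{align}
\bigl(\E \norm{R\Gamma R^* - \tau(\Gamma)A^2}_2^2\bigr)^{1/2} &\leq \lambda \norm{\Gamma}_4, \label{eq: comp 1} \\
\bigl(\E \norm{R\Gamma (R^\dagger)^*}_2^2\bigr)^{1/2} &\leq \lambda \norm{\Gamma}_4, \label{eq: comp 2} \\
\bigl(\E \norm{(AR - R) \# v}_2^2\bigr)^{1/2} &\leq \norm{a^2 - a}_2 + \norm{b^2 - b}_2. \label{eq: comp 3}
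\end{align}
\end{lemma}

\begin{proof}
In this proof, the size of a random element $Y$ means $(\E\norm{Y}_2^2)^{1/2}$. Let $Q = \E[A_1^*A_1] = (\Phi^n \otimes \Phi^n)(A^2)$. Then $\norm{Q - \tau(A^2)} \leq 1$ and $\norm{Q - \tau(A^2)}_2 \leq \rho^n$. Hence
\[
\norm{Q}_4 \leq \tau(A^2) + \rho^{n/2}.
\]

Write $R\Gamma R^* = k^{-1}\sum_{j,l} \zeta_j \overline{\zeta_l} A_j \Gamma A_l^*$. The diagonal part is an average of $k$ independent terms with mean $A(\Phi^n \otimes \Phi^n)(\Gamma)A$. Its difference from $\tau(\Gamma)A^2$ therefore has size at most $(k^{-1/2} + \rho^n)\norm{\Gamma}_2$. The terms with $j < l$ are mutually orthogonal because of the phases, and so are those with $j > l$. By independence and H\"older's inequality, for $j \neq l$,
\[
\E\norm{A_j \Gamma A_l^*}_2^2 = \tau(\Gamma^* Q \Gamma Q) \leq \norm{\Gamma}_4^2 \norm{Q}_4^2.
\]
So the off-diagonal part has size at most $2\norm{\Gamma}_4\norm{Q}_4$, and \eqref{eq: comp 1} follows.

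Similarly, $R\Gamma(R^\dagger)^* = k^{-1}\sum_{j,l} \zeta_j\zeta_l A_j \Gamma (A_l^\dagger)^*$. The $\zeta_j^2$ are independent signs, so the diagonal part has size at most $k^{-1/2}\norm{\Gamma}_2$. For $j \neq l$, we have $\E\norm{A_j \Gamma (A_l^\dagger)^*}_2^2 = \tau(\Gamma^* Q \Gamma Q^\dagger)$, so the off-diagonal part is bounded as before. This proves \eqref{eq: comp 2}.

Finally, $(AR - R) \# v = k^{-1/2}\sum_j \zeta_j (a^2 v_j b^2 - a v_j b)$, where $v_j = u_{g_j} v u_{h_j}$ is unitary. The terms are orthogonal, and $\norm{a^2v_jb^2 - av_jb}_2 \leq \norm{a^2 - a}_2 + \norm{b^2 - b}_2$. This gives \eqref{eq: comp 3}.
\end{proof}

\subsection{Rotating one corner at a time}

For projections $p, q \in \cM$, we have $\norm{pCq}_2^2 = \tau(p)\tau(q)$. The error in the next proposition is thus quadratic in the size of the corner.

\begin{proposition} \label{prop: corner}
Let $K$ be as in Lemma \ref{lem: long words}. Let $p, q \in \cM$ be projections, let $\cE \subseteq \cM$ be finite, and let $\gamma > 0$. There is $\alpha \in \Aut_\cB(\cN)$ such that
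\begin{enumerate}[(1)]
\item $\norm{\alpha(x) - x}_2 < \gamma$ for $x \in \cE \cup \{C - pCq\}$;
\item $\dist(\alpha(pCq),\cM) < 13K^2\tau(p)\tau(q) + \gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
By density, we may assume that $\cE \subseteq \C G$. Fix $\epsilon \in (0,1)$. Below, $O(\epsilon)$ denotes a number or an $L^2$-vector bounded by $\epsilon$ times a constant depending only on $K$.

By the Kaplansky density theorem, choose self-adjoint contractions $a, b \in \C G$ with $\norm{a - p}_2 < \epsilon$ and $\norm{b - q}_2 < \epsilon$, and add them to $\cE$. Choose $n$ and $k$ with $\rho^{n/2} < \epsilon$ and $k^{-1/2} < \epsilon$, and adopt Notation \ref{not: R}. With $y = aCb$, we have
\begin{equation} \label{eq: a and b}
y = pCq + O(\epsilon) = A^2 \# C + O(\epsilon), \qquad \lambda = 2\tau(p)\tau(q) + O(\epsilon).
\end{equation}

We next choose a long word. For $g \in G$ with $c(g) \neq 0$, and for a value $R = \sum_{f,h} r(f,h)\, u_f \otimes u_h$ of our random element, put $w = R \# u_g \in \C G$. For real $\xi \in \ell^2(G)$, put
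\[
T(\xi) = \norm{c(g)}_2^{-2} \Bigl( i\sum_{h} \xi(h)\, u_h \otimes u_{h^{-1}g} \Bigr)^* R^*, \qquad
\eta(\xi) = \norm{c(g)}_2^{-2} \sum_{f,h} r(f,h) \ip{u_f\xi, c(fgh)}\, u_{fgh}.
\]
Both depend $\norm{\cdot}_2$-continuously on $\xi$. If $\xi$ is finitely supported, then $T(\xi) \in \C G \odot \C G$, and testing \eqref{eq: score} on group elements gives $\eta_{T(\xi)} = \eta(\xi)$. Write
\[
T = T(c(g)) = \norm{c(g)}_2^{-2}\, \partial(u_g)^*R^*.
\]
We make three observations.
\begin{itemize}
\item We have $\norm{T^\dagger}_2 = \norm{T}_2 \leq \norm{R}/\norm{c(g)}_2$.
\item By \eqref{eq: Leibniz}, $\norm{\partial(w) - R\,\partial(u_g)} \leq \sum_{f,h} |r(f,h)| (\norm{c(f)} + \norm{c(h)})$, a bound independent of $g$.
\item Since $c(fgh) = c(f) + u_f c(g) + u_{fg}c(h)$, we have
\[
\norm{\eta(c(g)) - w}_2 \leq \norm{c(g)}_2^{-1} \sum_{f,h} |r(f,h)| \bigl(\norm{c(f)}_2 + \norm{c(h)}_2\bigr).
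\]
\end{itemize}
There are only finitely many values of $R$. By Lemma \ref{lem: long words}, we can therefore fix $g$ with $\norm{c(g)}_8 \leq K\norm{c(g)}_2$ such that, for every value of $R$,
\begin{equation} \label{eq: small terms}
\max_{x \in \cE} \norm{\partial(x)}\norm{T}_2 < \epsilon, \qquad \norm{\partial(w) - R\,\partial(u_g)}\norm{T}_2 < \epsilon, \qquad \norm{\eta(c(g)) - w}_2 < \epsilon.
\end{equation}

Now we choose $R$. Let $d = \partial(u_g)/\norm{c(g)}_2$, so that $\norm{d}_2 = 1$ and $\norm{d}_8 \leq K$. Then
\[
R\,\partial(u_g)T = R(dd^*)R^*, \qquad R\,\partial(u_g)T^\dagger = R\bigl(d(d^\dagger)^*\bigr)(R^\dagger)^*.
\]
Here $\tau(dd^*) = 1$, and both $dd^*$ and $d(d^\dagger)^*$ have $4$-norm at most $K^2$. Apply \eqref{eq: comp 1} to $dd^*$, \eqref{eq: comp 2} to $d(d^\dagger)^*$, and \eqref{eq: comp 3} to $u_g$. By Markov's inequality, each of the three norms exceeds twice its bound with probability at most $1/4$. Fix a value of $R$ for which none of them does. Using \eqref{eq: a and b} and \eqref{eq: small terms}, we obtain
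\begin{equation} \label{eq: good R}
\norm{\partial(w)T - A^2}_2 + \norm{\partial(w)T^\dagger}_2 \leq 8K^2\tau(p)\tau(q) + O(\epsilon), \qquad awb = w + O(\epsilon).
\end{equation}

The operators $\partial(w)$ and $\partial(x)$ are bounded. Hence \eqref{eq: small terms} and \eqref{eq: good R} remain true when $T$ and $\eta(c(g))$ are replaced by $T(\xi)$ and $\eta(\xi)$, for a finitely supported real $\xi$ close enough to $c(g)$. Applying Lemma \ref{lem: directions} to $T(\xi)$ gives a tangent derivation $D$ with
\[
Dx = O(\epsilon) \quad (x \in \cE), \qquad DC = -w + O(\epsilon), \qquad \norm{Dw - y}_2 \leq 8K^2\tau(p)\tau(q) + O(\epsilon).
\]
Since $a, b \in \cE$, the Leibniz rule gives $Dy = -awb + O(\epsilon) = -w + O(\epsilon)$. Consequently $D(C - y) = O(\epsilon)$, and the elements $z_\pm = y \pm iw$ satisfy
\[
\norm{Dz_\pm \mp iz_\pm}_2 \leq \norm{Dy + w}_2 + \norm{Dw - y}_2 \leq 8K^2\tau(p)\tau(q) + O(\epsilon).
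\]

Finally, apply Lemma \ref{lem: calculus}(3) with $t = \pi/2$ and $\omega \in \{0, \pm 1\}$. We obtain $\alpha \in \Aut_\cB(\cN)$ which moves $\cE$ and $C - y$ by $O(\epsilon)$ and satisfies $\norm{\alpha(z_\pm) \mp iz_\pm}_2 \leq 4\pi K^2\tau(p)\tau(q) + O(\epsilon)$. Because $y = (z_+ + z_-)/2$ and $-w = (iz_+ - iz_-)/2$, it follows that
\[
\norm{\alpha(y) + w}_2 \leq 4\pi K^2\tau(p)\tau(q) + O(\epsilon).
\]
As $w \in \cM$ and $y = pCq + O(\epsilon)$, both assertions hold once $\epsilon$ is small enough.
\end{proof}

We now treat all the corners of a fine partition in succession. Each rotation almost fixes what the earlier ones have produced, and errors in different corners are orthogonal.

\begin{proposition} \label{prop: circular}
For every finite $\cE \subseteq \cM$ and $\gamma > 0$, there is $\alpha \in \Aut_\cB(\cN)$ such that $\norm{\alpha(x) - x}_2 < \gamma$ for $x \in \cE$ and $\dist(\alpha(C),\cM) < \gamma$.
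\end{proposition}

\begin{proof}
Fix $m \in \N$ with $13K^2/m < \gamma/2$. Since $\cM$ is a $\mathrm{II}_1$ factor, there are projections $p_1,\dots,p_m \in \cM$ of trace $1/m$ with sum $1$. Add them to $\cE$, and list the corners $p_iCp_j$ as $y_1,\dots,y_{m^2}$. Let $\epsilon > 0$. In this proof, the constants in $O(\epsilon)$ depend only on $m$.

Choose $\alpha_1,\dots,\alpha_{m^2}$ inductively. To obtain $\alpha_l$, apply Proposition \ref{prop: corner} to the corner $y_l$, the set $\cE \cup \{w_1,\dots,w_{l-1}\}$, and the tolerance $\epsilon$; then put $w_l = E_\cM(\alpha_l(y_l))$. If $y_{l'} = p_iCp_j$ with $l' \neq l$, then $y_{l'} = p_i(C - y_l)p_j$, so $\alpha_l(y_{l'}) = y_{l'} + O(\epsilon)$.

Let $\alpha = \alpha_{m^2} \cdots \alpha_1$. It moves $\cE$ by $O(\epsilon)$. The factors preceding $\alpha_l$ move $y_l$ by $O(\epsilon)$, and the factors following it move $w_l$ by $O(\epsilon)$. Thus, if $y_l = p_iCp_j$,
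\[
\norm{p_i\alpha(C)p_j - w_l}_2 = \norm{\alpha(y_l) - w_l}_2 + O(\epsilon) \leq 13K^2/m^2 + O(\epsilon).
\]
Since $E_\cM$ is $\cM$-bimodular,
\[
\dist(\alpha(C),\cM) = \Bigl( \sum_{i,j} \dist(p_i\alpha(C)p_j,\cM)^2 \Bigr)^{1/2} \leq \frac{13K^2}{m} + O(\epsilon).
\]
Taking $\epsilon$ small finishes the proof.
\end{proof}

\section{Proof of the Main Result} \label{sec: main}

\begin{theorem} \label{thm: main}
Let $G$ be a finitely presented icc group with $\bet(G) > 0$. Then
\[
L(G) \cong L(G) * L(\F_\infty).
\]
More precisely, let $H \leq G$ be a finitely generated subgroup on which some non-inner cocycle $G \to \ell^2(G)$ vanishes, such as $H = \{e\}$. For every finite $\cE_0 \subseteq L(G)$ and $\epsilon > 0$, there is an isomorphism $\sigma: L(G) \to L(G) * L(\F_\infty)$ which fixes $L(H)$ pointwise and satisfies $\norm{\sigma(x) - x}_2 < \epsilon$ for $x \in \cE_0$.
\end{theorem}

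\begin{proof}
By Corollary \ref{cor: cocycle}, we are in the setting of Notation \ref{not: standing}. We verify the hypothesis of Lemma \ref{lem: intertwining} for $\cB \subseteq \cM \subseteq \cN$. Let $\cE$, $\cY$, and $\gamma$ be given. By density, and after enlarging $\cE$, we may assume that $\cY$ consists of $*$-polynomials in the elements of $\cE$ and $C_1,\dots,C_r$.

Let $\gamma' > 0$. For $j = 1,\dots,r$ in turn, apply Proposition \ref{prop: circular} in the algebra $\cM * \mathrm{W}^*(C_j, C_{r+1}, C_{r+2}, \dots)$ to the circular element $C_j$, the set $\cE \cup \{w_1,\dots,w_{j-1}\}$, and the tolerance $\gamma'$. Extend the resulting automorphism to $\alpha_j \in \Aut_\cB(\cN)$ by letting it fix $C_i$ for $i \leq r$, $i \neq j$. Then put $w_j = E_\cM(\alpha_j(C_j))$, so that $\norm{w_j} \leq 2$.

The automorphism $\alpha = \alpha_r \cdots \alpha_1$ satisfies
\[
\norm{\alpha(x) - x}_2 < r\gamma' \quad (x \in \cE), \qquad \norm{\alpha(C_j) - w_j}_2 < r\gamma' \quad (j \leq r).
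\]
Polynomials are $\norm{\cdot}_2$-Lipschitz on operator norm balls. So if $\gamma'$ is small enough, then $\alpha$ moves $\cE$ by less than $\gamma$, and each $\alpha(y)$ with $y \in \cY$ is within $\gamma$ of the corresponding polynomial in $\cE$ and $w_1,\dots,w_r$. That polynomial lies in $\cM$, so Lemma \ref{lem: intertwining} applies.
\end{proof}

\begin{remark}
The theorem gives $L(G) \cong L(G * \F_n)$ for $1 \leq n \leq \infty$. In particular, no finitely presented icc group with $\bet(G) > 0$ is $\mathrm{W}^*$-superrigid. The case $G = \F_2$ is the theorem of \cite{OAIiso}, which was not used in the proof.
\end{remark}

We now return to free entropy. Following \cite{JP}, we write $\overline{\chi}(\bZ \mid \cQ)$ for Shlyakhtenko's microstates free entropy conditioned on a subalgebra $\cQ$ \cite{Shl02}. The equivalence of the first four conditions below is known \cite{MS,Shl21,Shl26}. What is new is that they imply the last three.

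\begin{corollary} \label{cor: dichotomy}
Let $G$ be a finitely presented sofic icc group, and let $\bX$ consist of the real and imaginary parts of a finite generating set. The following are equivalent.
\begin{enumerate}[(1)]
\item $\bet(G) > 0$.
\item $\delta^*(\bX) > 1$.
\item $\delta_0(\bX) > 1$.
\item $L(G)$ is not strongly $1$-bounded.
\item $L(G)$ is generated by a diffuse subalgebra $\cQ$ and a nonempty finite self-adjoint tuple $\bZ$ with $\overline{\chi}(\bZ \mid \cQ) > -\infty$.
\item $L(G)$ is a free product of two diffuse tracial von Neumann algebras.
\item $L(G) \cong L(G) * L(\F_\infty)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The equivalence of (1)--(4) follows from \cite{MS} and \cite[Theorems A and C]{Shl26}. Theorem \ref{thm: main} gives (1)$\implies$(7), and (7)$\implies$(6) is trivial. Since $G$ is sofic, every subalgebra of $L(G)$ is Connes-embeddable. A free product of two diffuse Connes-embeddable algebras is not strongly $1$-bounded (see \cite{Jung} and \cite[\S 2]{CIKE}), so (6)$\implies$(4).

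If (7) holds, write $L(G) = \cQ * \mathrm{W}^*(Z)$ with $Z$ a standard semicircular element and $\cQ$ diffuse. Asymptotic freeness of GUE matrices and the random matrix description of conditional entropy in \cite[\S 4]{JP} give $\overline{\chi}(Z \mid \cQ) \geq \frac12 \log 2\pi e$. Thus (5) holds.

Finally, assume (5), with $\bZ$ an $m$-tuple. Choose generators $\bY$ for $\cQ$ such that $Y_1$ has diffuse distribution. By \cite[\S 4]{JP}, there are microstates $\bY^{(n)}$ for $\bY$ along an ultrafilter, relative to which $\bZ$ has finite entropy. So there is a constant $K_1$ such that, for every neighborhood of the law of $(\bZ,\bY)$, the conditional microstate space has volume at least $\exp(-n^2(K_1 + m\log n))$ along the ultrafilter. A $\norm{\cdot}_2$-ball of radius $\epsilon$ has volume at most $\exp(n^2(K_2 + m\log \epsilon - m\log n))$, for a constant $K_2$. The $\epsilon$-covering numbers of these spaces are therefore at least $\exp(n^2(m\log(1/\epsilon) - K_1 - K_2))$. They bound from below the covering numbers relative to $Y_1^{(n)}$ that define the $1$-bounded entropy \cite[Appendix A]{Hayes}. Letting $\epsilon \to 0$ shows that this entropy is infinite, which is (4).
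\end{proof}

Our last application combines Theorem \ref{thm: main} with the structure of normalizers in amalgamated free products, due to Ioana \cite{IoanaAFP} and Vaes \cite{Vaes}. We use Popa's notation $\cP \prec \cQ$ for intertwining of subalgebras. If a group of unitaries generates $\cP$, then $\cP \not\prec \cQ$ if and only if the group contains a sequence $v_n$ with $\norm{E_\cQ(xv_ny)}_2 \to 0$ for all $x$ and $y$ in the ambient algebra \cite{PopaStrong}.

\begin{fact}[{\cite[Theorem A]{Vaes}}] \label{fact: Vaes}
Let $\mathcal{A}$ be an amenable subalgebra of a tracial amalgamated free product $\cQ_1 *_{\cQ} \cQ_2$, and let $\mathcal{R}$ be the von Neumann algebra generated by its normalizer. Then $\mathcal{A} \prec \cQ$, or $\mathcal{R} \prec \cQ_i$ for some $i$, or $\mathcal{R}$ is amenable relative to $\cQ$.
\end{fact}

\begin{corollary} \label{cor: Cartan}
Let $G$ be a finitely presented group with $\bet(G) > 0$, and let $G \curvearrowright \Omega$ be a free ergodic probability measure preserving action. Then every Cartan subalgebra of $L^\infty(\Omega) \rtimes G$ is unitarily conjugate to $L^\infty(\Omega)$.
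\end{corollary}

\begin{proof}
The union of the finite conjugacy classes of $G$ is an amenable normal subgroup, so it is finite because $\bet(G) > 0$ \cite{CG}. The quotient $\bar G$ is finitely presented and icc, and $\bet(\bar G) > 0$. By Theorem \ref{thm: main}, $L(\bar G) = \cM_1 * \cM_2$ with $\cM_1$ and $\cM_2$ diffuse. Let $\cP = L^\infty(\Omega) \rtimes G$, and define the embedding
\[
\Delta: \cP \to \cP \vt L(\bar G) = (\cP \vt \cM_1) *_{\cP \otimes 1} (\cP \vt \cM_2), \qquad \Delta(fu_g) = fu_g \otimes u_{\bar g}.
\]
Let $\mathcal{A} \subseteq \cP$ be a Cartan subalgebra. The normalizer of $\Delta(\mathcal{A})$ generates an algebra containing $\Delta(\cP)$. We rule out the last two alternatives in Fact \ref{fact: Vaes}.

Suppose that $\Delta(\cP)$ is amenable relative to $\cP \otimes 1$. Then there is a $\Delta(\cP)$-central state on $\cP \vt B(\ell^2(\bar G))$. Its restriction to $1 \otimes \ell^\infty(\bar G)$ is an invariant mean, which is impossible.

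Next, $L(\bar G) \not\prec \cM_i$, because the other free factor is diffuse. So there are $g_n \in G$ with $\norm{E_{\cM_i}(xu_{\bar g_n}y)}_2 \to 0$ for all $x, y \in L(\bar G)$. Testing on elementary tensors, we see that the unitaries $\Delta(u_{g_n})$ witness $\Delta(\cP) \not\prec \cP \vt \cM_i$.

It follows that $\Delta(\mathcal{A}) \prec \cP \otimes 1$. If $\mathcal{A} \not\prec L^\infty(\Omega)$, there would be unitaries $v_n \in \mathcal{A}$ each of whose Fourier coefficients tends to zero in $\norm{\cdot}_2$. Since $G \to \bar G$ has finite kernel, the $\Delta(v_n)$ would then witness $\Delta(\mathcal{A}) \not\prec \cP \otimes 1$. Hence $\mathcal{A} \prec L^\infty(\Omega)$, and the two Cartan subalgebras are unitarily conjugate by \cite[Theorem A.1]{PopaBetti}.
\end{proof}

\begin{remark}
Finite presentation enters the proof of Theorem \ref{thm: main} only through Corollary \ref{cor: cocycle}. The theorem therefore holds for any finitely generated icc group with $\bet(G) > 0$ whose $\ell^2$-cocycles are cut out by finitely many relations. We do not know whether it holds for all icc groups with $\bet(G) > 0$, or whether its conclusion holds for all factors generated by tuples of finite free Fisher information. In Corollary \ref{cor: dichotomy}, finite presentation cannot be dropped, since there is a finitely generated sofic icc group with $\bet = 0$ whose von Neumann algebra is $L(\F_2)$ \cite[Theorem B]{Shl26}.
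\end{remark}

\begin{thebibliography}{99}

\bibitem{BCG} P.~Biane, M.~Capitaine, and A.~Guionnet. Large deviation bounds for matrix Brownian motion. \emph{Invent. Math.} 152, 2003.

\bibitem{BS} P.~Biane and R.~Speicher. Stochastic calculus with respect to free Brownian motion and analysis on Wigner space. \emph{Probab. Theory Related Fields} 112, 1998.

\bibitem{CG} J.~Cheeger and M.~Gromov. $L_2$-cohomology and group cohomology. \emph{Topology} 25, 1986.

\bibitem{CIKE} I.~Chifan, A.~Ioana, and S.~Kunnawalkam Elayavalli. An exotic $\mathrm{II}_1$ factor without property Gamma. \emph{Geom. Funct. Anal.} 33, 2023.

\bibitem{CSU} I.~Chifan, T.~Sinclair, and B.~Udrea. Inner amenability for groups and central sequences in factors. \emph{Ergodic Theory Dynam. Systems} 36, 2016.

\bibitem{DabSPDE} Y.~Dabrowski. A free stochastic partial differential equation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 50, 2014.

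\bibitem{DabReversal} Y.~Dabrowski. Time reversal of free diffusions I. Preprint, 2014.

\bibitem{DI} Y.~Dabrowski and A.~Ioana. Unbounded derivations, free dilations, and indecomposability results for $\mathrm{II}_1$ factors. \emph{Trans. Amer. Math. Soc.} 368, 2016.

\bibitem{EO} A.~Erschler and N.~Ozawa. Finite-dimensional representations constructed from random walks. \emph{Comment. Math. Helv.} 93, 2018.

\bibitem{Hayes} B.~Hayes. 1-bounded entropy and regularity problems in von Neumann algebras. \emph{Int. Math. Res. Not.}, 2018.

\bibitem{IoanaAFP} A.~Ioana. Cartan subalgebras of amalgamated free product $\mathrm{II}_1$ factors. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48, 2015.

\bibitem{IoanaICM} A.~Ioana. Rigidity for von Neumann algebras. In \emph{Proceedings of the International Congress of Mathematicians}, 2018.

\bibitem{Jekel} D.~Jekel. On counterexamples to the unification of free entropy. arXiv:2610.27243, 2026.

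\bibitem{JP} D.~Jekel and J.~Pi. An elementary proof of the inequality $\chi \leq \chi^*$ for conditional free entropy. \emph{Doc. Math.} 29, 2024.

\bibitem{Jung} K.~Jung. Strongly 1-bounded von Neumann algebras. \emph{Geom. Funct. Anal.} 17, 2007.

\bibitem{MS} I.~Mineyev and D.~Shlyakhtenko. Non-microstates free entropy dimension for groups. \emph{Geom. Funct. Anal.} 15, 2005.

\bibitem{OAIentropy} OpenAI. A finite-entropy separation of microstates and nonmicrostates free entropy. Preprint, github.com/openai/math, 2026.

\bibitem{OAIiso} OpenAI. An isomorphism of the free group factors. Preprint, github.com/openai/math, 2026.

\bibitem{Peterson} J.~Peterson. $L^2$-rigidity in von Neumann algebras. \emph{Invent. Math.} 175, 2009.

\bibitem{PopaBetti} S.~Popa. On a class of type $\mathrm{II}_1$ factors with Betti numbers invariants. \emph{Ann. of Math.} 163, 2006.

\bibitem{PopaStrong} S.~Popa. Strong rigidity of $\mathrm{II}_1$ factors arising from malleable actions of $w$-rigid groups, I. \emph{Invent. Math.} 165, 2006.

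\bibitem{PV} S.~Popa and S.~Vaes. Unique Cartan decomposition for $\mathrm{II}_1$ factors arising from arbitrary actions of free groups. \emph{Acta Math.} 212, 2014.

\bibitem{Rordam} M.~R{\o}rdam. \emph{Classification of nuclear, simple $\mathrm{C}^*$-algebras}. Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{Shl02} D.~Shlyakhtenko. A microstates approach to relative free entropy. \emph{Internat. J. Math.} 13, 2002.

\bibitem{Shl09} D.~Shlyakhtenko. Lower estimates on microstates free entropy dimension. \emph{Anal. PDE} 2, 2009.

\bibitem{Shl21} D.~Shlyakhtenko. Von Neumann algebras of sofic groups with $\beta_1^{(2)} = 0$ are strongly 1-bounded. \emph{J. Operator Theory} 85, 2021.

\bibitem{ShlFuchsian} D.~Shlyakhtenko. On the $\mathrm{II}_1$ factors of Fuchsian groups. arXiv:2609.11074, 2026.

\bibitem{Shl26} D.~Shlyakhtenko. Vanishing of the first $L^2$-Betti number and $\mathrm{W}^*$-equivalence. arXiv:2612.45955, 2026.

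\bibitem{Stallings} J.~Stallings. On torsion-free groups with infinitely many ends. \emph{Ann. of Math.} 88, 1968.

\bibitem{TD} R.~Tucker-Drob. Invariant means and the structure of inner amenable groups. \emph{Duke Math. J.} 169, 2020.

\bibitem{Vaes} S.~Vaes. Normalizers inside amalgamated free product von Neumann algebras. \emph{Publ. Res. Inst. Math. Sci.} 50, 2014.

\bibitem{Voi94} D.~Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, II. \emph{Invent. Math.} 118, 1994.

\bibitem{Voi96} D.~Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, III. \emph{Geom. Funct. Anal.} 6, 1996.

\bibitem{Voi98} D.~Voiculescu. The analogues of entropy and of Fisher's information measure in free probability theory, V. \emph{Invent. Math.} 132, 1998.

\end{thebibliography}

\end{document}
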